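# Non-perturbative construction of the complex Grosse–Wulkenhaar model in four dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We remove the ultraviolet cutoff in the self-dual Grosse–Wulkenhaar model of a complex scalar field on four-dimensional Moyal space, at fixed deformation parameter and small positive coupling. After mass and wave function renormalization, the cutoff measures are tight and all their moments are uniformly bounded. Every limit point is non-Gaussian and has a nonzero anomalous dimension. The proof uses no expansion. It rests on an exact representation of the model as a log-concave, positively associated measure on interlacing arrays.

## 1. Introduction

### 1.1 The model

On Moyal space $\mathbb R^4_\theta$, with $\tilde x=2\Theta^{-1}x$, consider the action
$$\int Z\,\bar\phi(-\Delta+\tilde x^2+M^2)\phi+32\pi^2\lambda Z^2\,\bar\phi\star\phi\star\bar\phi\star\phi .$$
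Expand $\phi=(4\pi\sqrt\theta)^{-1}\sum\varphi_{ab}f_{ab}$ in the matrix basis [V, Ch. 2], where $a,b\in\mathbb N^2$. Call $|a|=a_1+a_2$ the *level* of $a$. Level $k$ contains $k+1$ indices, and there are $N_k=(k+1)(k+2)/2$ indices of level at most $k$.

Keep the indices of level at most $\Lambda\ge1$, and put $N=N_\Lambda$, $\Phi=\sqrt Z\varphi$ and $m=2+\theta M^2/4$. The action becomes
$$S(\Phi)=\sum_{a,b}(|a|+|b|+m)|\Phi_{ab}|^2+\frac\lambda2\operatorname{Tr}(\Phi^*\Phi)^2,\qquad \Phi\in\mathbb C^{N\times N}.\tag{1}$$
For $\lambda>0$ and $m\in\mathbb R$, let $\langle\cdot\rangle$ and $\|\cdot\|_q$ refer to the probability measure proportional to $e^{-S}d\Phi$. Put $G_{ab}=\langle|\Phi_{ab}|^2\rangle$. The measure is invariant under transposition, and under unitary transformations of the rows, or of the columns, within a level.

Fix a renormalized mass $\mu\ge1$. Our renormalization conditions are
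$$Z=1+\lambda\sum_b\frac{G_{0b}}{|b|+1},\qquad \langle|\varphi_{00}|^2\rangle=\frac{G_{00}}Z=\frac1\mu .\tag{2}$$
The coupling $\lambda$ does not depend on $\Lambda$.

### 1.2 Previous results

Grosse and Wulkenhaar [GW1] proved that the real model is renormalizable to all orders. The complex model, which belongs to the family studied by Langmann, Szabo and Zarembo [LSZ], is treated in [GMRV] and in Vignes-Tourneret's thesis [V, §3.5]. The thesis closes with the problem of constructing $\Phi^4_4$ on Moyal space non-perturbatively. The main results since then are the following.

* The beta function vanishes as a formal power series (Disertori, Gurau, Magnen and Rivasseau [DGMR]).
* The planar limit $\theta\to\infty$ is exactly solved [GW2, PW, GHW], with anomalous exponent $\arcsin(\pi\lambda)/\pi$. The complex matrix model is solved genus by genus [BH]. These results do not sum over genera and do not produce a measure.
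* The super-renormalizable two-dimensional real model was constructed by Wang [W] and by Song, Weber and Wulkenhaar [SWW]. The latter state existence in four dimensions as a conjecture. Related tensor constructions such as [RV] are also super-renormalizable.

By contrast, the scaling limits of commutative lattice $\phi^4_4$ are Gaussian [ADC].

### 1.3 The result

**Theorem.** *Let $\mu\ge1$ and $0<\lambda\le1/40$.*

**(A) Existence.** *For every $\Lambda$ there is a bare mass $m$ satisfying (2). For any such choice, and all $a$ and $q,t\ge1$,*
$$\Big\|\sum_{|b|\le t}|\varphi_{ab}|^2\Big\|_q\le C_q\,t,\tag{3}$$
*where $C_q$ depends only on $q$. The laws of $\varphi$ are tight in the Hilbert space $\mathcal H_s\subset\mathcal S'(\mathbb R^4)$ with squared norm $\sum(1+|a|+|b|)^{-s}|\varphi_{ab}|^2$, for every $s>3$. All moments converge along every weakly convergent subsequence $\Lambda\to\infty$. We call the limits* continuum measures.

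**(B) The coupling is not renormalized.** *If $|a|\ne|c|$ and $|b|\ne|d|$, every continuum measure satisfies*
$$\langle\varphi_{ab}\bar\varphi_{cb}\varphi_{cd}\bar\varphi_{ad}\rangle=-\lambda\,\frac{\langle|\varphi_{ab}|^2|\varphi_{cd}|^2-|\varphi_{cb}|^2|\varphi_{ad}|^2\rangle}{(|c|-|a|)(|d|-|b|)}.\tag{4}$$

**(C) Non-triviality.** *As $\lambda\to0$ and $\Lambda\to\infty$ in any manner, $\varphi$ converges, in law and with all moments, to the free field with propagator $C_{ab}=(\mu+|a|+|b|)^{-1}$. For fixed indices as in (B), and uniformly over continuum measures,*
$$\langle\varphi_{ab}\bar\varphi_{cb}\varphi_{cd}\bar\varphi_{ad}\rangle=-\lambda\,C_{ab}C_{cb}C_{cd}C_{ad}+o(\lambda).\tag{5}$$
*For all sufficiently small $\lambda>0$, no continuum measure is Gaussian.*

**(D) Anomalous dimension.** *For every $\varepsilon\in(0,1)$ there are $\lambda_1,C>0$, depending only on $\varepsilon$ and $\mu$, such that for $\lambda\le\lambda_1$ and $C\le|a|\le\Lambda$,*
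$$C^{-1}\Lambda^{(1-\varepsilon)\lambda}\le Z\le C\Lambda^{(1+\varepsilon)\lambda},\qquad C^{-1}|a|^{-1-(1+\varepsilon)\lambda}\le\langle|\varphi_{a0}|^2\rangle\le C|a|^{-1-(1-\varepsilon)\lambda}.$$
*In particular $Z\to\infty$, and the two-point bounds hold for every continuum measure.*

To my knowledge this is the first construction of an interacting, just-renormalizable scalar field on four-dimensional Moyal space as a probability measure at finite $\theta$.

The method needs a complex field, so the real model remains open. I do not prove uniqueness of the limit point, or agreement with perturbation theory beyond the orders stated.

### 1.4 Outline

Each row of $\Phi$ defines a rank-one perturbation of the kinetic matrix, and we use the resulting eigenvalue shifts as variables (§3). They are random analogues of the angle function of the planar solution [GW2, PW].

Two estimates hold for every bare mass. A domination inequality propagates the renormalization condition to all scales (§4). A concentration inequality, which comes from the growing multiplicity of the levels, shows that the divergent part of the field strength is deterministic (§§5–6). Ward identities then identify the limit (§§7–9).

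Constants $C,c_0>0$ are absolute unless stated otherwise.

## 2. Standard tools

**(T1) Holley and FKG inequalities** [KR]. Let $g_1,g_2$ be probability densities with respect to a product of $\sigma$-finite measures on $[-\infty,\infty]$. Suppose
$$g_1(z)g_2(z')\le g_1(z\wedge z')\,g_2(z\vee z').$$
Then increasing functions have at least as large a mean under $g_2$ as under $g_1$. If this *lattice condition* holds with $g_1=g_2$, increasing functions are positively correlated.

On increasing sequences, the Vandermonde product $\Delta(z)=\prod_{i<j}(z_j-z_i)$ satisfies
$$\Delta(z)\Delta(z')\le\Delta(z\wedge z')\Delta(z\vee z').\tag{6}$$
Indeed, the factor for a pair $i<j$ changes only if $z_i-z_i'$ and $z_j-z_j'$ have opposite signs. It then increases by $|z_i-z_i'||z_j-z_j'|$.

**(T2) Log-concavity** [Bo, BMP]. Affine images and weak limits of log-concave laws are log-concave. A real log-concave variable $X$ is constant or has a density, and $\|X\|_q\le Cq\|X\|_1$. Consequently
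$$\langle e^{|X|}\rangle\le e^{C\|X\|_1}\qquad\text{if }\|X\|_1\le c_0.$$
If $X\ge0$, then $\langle X^2\rangle\le2\langle X\rangle^2$.

**(T3) Gelfand–Tsetlin patterns** [Ba]. Let $H=U\operatorname{diag}(z)U^*$ with $U$ Haar distributed in $U(n)$. The spectra of the upper-left corners of $H$ are uniformly distributed on the polytope of interlacing triangular arrays with top row $z$. If $z$ has repeated entries, "uniformly" refers to the coordinates not forced to be constant. That case also follows from the change of variables in Lemma 1 below, applied to a uniform unit vector.

## 3. A log-concave representation

Let $E=\operatorname{diag}(|a|)$, with eigenvalues $e_1\le\dots\le e_N$. Set $e_j=\infty$ for $j>N$. List the rows $v_1,\dots,v_N$ of $\Phi$ in **any order**, and let $x_i$ be $m$ plus the level of $v_i$. Put
$$B_i=E+\lambda\sum_{j\le i}v_j^*v_j,$$
and let $y^i_1\le\dots\le y^i_N$ be its eigenvalues. They interlace:
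$$y^0=e,\qquad y^{i-1}_j\le y^i_j\le y^{i-1}_{j+1},\tag{7}$$
where $y^{i-1}_{N+1}=\infty$. Hence $e_j\le y^i_j\le e_{j+i}$. Call $y^i_j$ *frozen* if $e_j=e_{j+i}$, and *free* otherwise.

**Lemma 1.** *With $x_{N+1}=0$, the free coordinates have density proportional to*
$$\Delta(y^N)\exp\Big(-\frac1{2\lambda}\sum_j(y^N_j)^2-\frac1\lambda\sum_{i=1}^N(x_i-x_{i+1})\sum_jy^i_j\Big)\tag{8}$$
*on the polyhedron (7). For every $m\in\mathbb R$, this density is log-concave and satisfies the lattice condition.*

*Proof.* We use the classical change of variables for rank-one updates; compare [FR, DW].

Let $B$ be Hermitian, with distinct eigenvalues $z_1<\dots<z_r$ of multiplicities $d_k$. Let $w_k$ be $\lambda$ times the squared norm of the projection of $v^*$ on the $k$-th eigenspace. Passing to $B+\lambda v^*v$ moves one copy of each $z_k$ to a point $s_k$, where
$$1+\sum_k\frac{w_k}{z_k+t}=\prod_k\frac{s_k+t}{z_k+t},\qquad w_k=\frac{\prod_l|s_l-z_k|}{\prod_{l\ne k}|z_l-z_k|}.\tag{9}$$
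This is a bijection between $w\in(0,\infty)^r$ and sequences $z_1<s_1<z_2<\dots<z_r<s_r$. Since $\partial w_k/\partial s_l=w_k/(s_l-z_k)$, Cauchy's determinant gives $dw=\Delta(s)\,ds/\Delta(z)$.

Lebesgue measure in $v$ therefore pushes forward to a constant times
$$\prod_kw_k^{d_k-1}dw=\frac{\Delta(s)\prod_{k,l}|s_l-z_k|^{d_k-1}}{\prod_{k<l}(z_l-z_k)^{d_k+d_l-1}}\,ds=\frac{\Delta^*(B+\lambda v^*v)}{\Delta^*(B)}\,ds.$$
Here $\Delta^*$ is the Vandermonde product of the eigenvalues, listed with multiplicity, with the zero factors omitted.

Apply this to $v_1,\dots,v_N$ in turn. The multiplicities are almost everywhere constant, and $B_N$ has simple spectrum. The factors telescope to a constant times $\Delta(y^N)$. Finally,
$$\lambda S=\sum_ix_i(\operatorname{Tr}B_i-\operatorname{Tr}B_{i-1})+\tfrac12(\operatorname{Tr}B_N^2-\operatorname{Tr}E^2),$$
which gives (8). The polyhedron is convex and closed under $\wedge$ and $\vee$. The last assertion follows from log-concavity of $\Delta$ and from (6). ∎

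Put row $a$ first and define its *shifts* $\xi^a_k=y^1_{N_k}-k$ for $0\le k\le\Lambda$. They depend only on that row, and their joint law is log-concave. They satisfy $0\le\xi^a_k\le1$ for $k<\Lambda$, and $\xi_\Lambda^a\ge0$. With $w^a_k=\lambda\sum_{|b|=k}|\Phi_{ab}|^2$, formula (9) gives
$$F_a(t):=1+\sum_k\frac{w_k^a}{k+t}=\prod_k\Big(1+\frac{\xi_k^a}{k+t}\Big),\qquad\sum_k\xi_k^a=\sum_kw_k^a,\tag{10}$$
and
$$\lambda|\Phi_{a0}|^2=\xi^a_0\,\Pi^a_0,\qquad\text{where}\quad\Pi^a_L:=\prod_{l>L}\Big(1+\frac{\xi_l^a}l\Big).\tag{11}$$
We write
$$f(t)=\langle F_0(t)\rangle,\qquad\omega_k=\langle w^0_k\rangle,\qquad\gamma_k=\langle\xi^0_k\rangle .$$
Thus $Z=f(1)$.

**Lemma 2.** *Take rows $a\ne c$ as the first two rows, and let $\mathcal G$ be generated by $y^2,\dots,y^N$. Given $\mathcal G$, the variables $\xi^a_k$ are independent, with densities proportional to $e^{-(|a|-|c|)\xi/\lambda}$ on certain intervals. The same holds for $\xi^c$, on the same intervals, with $a$ and $c$ exchanged. The interval is $[0,y^2_1]$ for $k=0$, and $[y^2_{N_k-1}-k,\ y^2_{N_k}-k]$ for $1\le k<\Lambda$.*

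*In particular, $\xi^0$ stochastically dominates every $\xi^a$.*

*Proof.* The matrices $B_2,\dots,B_N$ do not depend on the order of the first two rows. By (7) and (8), given $\mathcal G$, the coordinates $y^1_j$ are independent. Each has weight $e^{-(x_1-x_2)y/\lambda}$ on $[\max(e_j,y^2_{j-1}),\min(e_{j+1},y^2_j)]$, where $y_0^2=-\infty$. ∎

## 4. Domination and the choice of the bare mass

**Lemma 3.** *For every $m\in\mathbb R$, $t>0$ and integer $0\le L<|a|$,*
$$G_{a0}\le\frac{\langle\Pi_L^0\rangle}{|a|-L}\le\Big(1+\frac t{L+1}\Big)\frac{f(t)}{|a|-L}.$$

*Proof.* Let $p=N_L+1$, so that $e_p=L+1$. Put row $a$ first, then the $p-1$ rows of level at most $L$ in non-increasing order of level, then the rest.

Consider the triangle of coordinates $y^i_j$ with $i\ge1$ and $i+j\le p$. It is a Gelfand–Tsetlin pattern with top row $(e_1,\dots,e_p)$. It determines $\xi^a_l$ for $l\le L$, while $\Pi^a_L$ is a function of the remaining coordinates. Condition on those remaining coordinates.

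Let $\rho$ be the uniform law on such patterns, tilted by $\exp(-\vartheta\sum_{j<p}y^1_j)$, where
$$\vartheta=(x_1-x_2)/\lambda=(|a|-L)/\lambda.$$
The conditional law of the triangle has a decreasing density with respect to $\rho$. This is because $x_2\ge\dots\ge x_p$, and the only further constraints are the upper bounds $y^i_{p-i}\le y^{i+1}_{p-i}$. By the FKG inequality for $\rho$, the conditional mean of the increasing function
$$Y=\frac1{L!}\prod_{l=0}^L(l+\xi_l^a)$$
is at most its mean under $\rho$.

By (T3), under $\rho$ the numbers $y^1_1,\dots,y^1_{p-1}$ are the eigenvalues of the compression of $\operatorname{diag}(e_1,\dots,e_p)$ to $u^\perp$. The unit vector $u$ has density proportional to $\exp(\vartheta\sum e_j|u_j|^2)$.

Since $e_1=0$, the determinant of this compression is $|u_1|^2e_2\cdots e_p$. Cancelling the frozen eigenvalues gives $Y=(L+1)|u_1|^2$.

The variables $|u_j|^2$, $j<p$, are independent exponentials of rates $\vartheta(L+1-e_j)$, conditioned on the decreasing event that their sum is at most $1$. So the mean of $Y$ under $\rho$ is at most $1/\vartheta$. By (11) and Lemma 2,
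$$\lambda G_{a0}=\langle Y\Pi^a_L\rangle\le\vartheta^{-1}\langle\Pi^a_L\rangle\le\vartheta^{-1}\langle\Pi^0_L\rangle .$$

For the second inequality, note that $(1+\xi/l)/(1+\xi/(l+t))$ increases with $\xi$. Bound it by its value at $\xi=1$ for $L<l<\Lambda$, and by its limit at $\xi=\infty$ for $l=\Lambda$. The product telescopes, giving $\Pi^0_L\le(1+t/(L+1))F_0(t)$. ∎

Define the logarithmic slope
$$\sigma(t)=-\frac{tf'(t)}{f(t)}=\frac t{f(t)}\sum_k\frac{\omega_k}{(k+t)^2}.\tag{12}$$

**Proposition 4.** *Let $\lambda\le1/40$. For every $m$ such that $G_{00}\le f(1)$,*
$$\sigma(t)\le19\lambda\quad(t\ge1),\qquad f(3\Lambda)\le3,\qquad\sum_k\omega_k\le304\lambda\Lambda .\tag{13}$$
*Moreover, (2) has a solution $m$.*

*Proof.* For $|a|=k\ge1$, transposition symmetry gives $\omega_k=\lambda(k+1)G_{a0}$. Lemma 3 with $L+1=\lceil k/2\rceil$ and $t=k$ yields
$$\omega_k\le6\lambda f(k)\qquad(k\ge1).\tag{14}$$
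By hypothesis, $\omega_0\le\lambda f(1)$.

Suppose $\sigma\le1/2$ on $[1,t)$, which is vacuous for $t=1$. Then $f(k)\le(t/k)^{1/2}f(t)$ for $1\le k\le t$, and $f(k)\le f(t)$ for $k>t$. Hence
$$\sigma(t)\le\lambda\Big(t^{-1/2}+\frac6t\sum_{1\le k\le t}(t/k)^{1/2}+6t\sum_{k>t}(k+t)^{-2}\Big)\le19\lambda<\tfrac12 .$$
By continuity, this bound holds for all $t\ge1$.

At $t=3\Lambda$, (12) gives $\sigma f\ge\frac34(f-1)$. So $f(3\Lambda)\le3$, and then $f(3\Lambda)-1\le76\lambda$. Since $\sum\omega_k\le4\Lambda(f(3\Lambda)-1)$, we obtain (13).

The function $m\mapsto\mu G_{00}/f(1)$ is continuous and tends to $0$ as $m\to+\infty$. If it never took the value $1$, then (13) would hold for every $m$. By (10) and Lemma 2, $\langle\operatorname{Tr}\Phi^*\Phi\rangle$ would then be bounded in $m$. But this mean tends to infinity as $m\to-\infty$, because $m$ exponentially tilts the unbounded variable $\operatorname{Tr}\Phi^*\Phi$. ∎

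From now on, $\lambda\le1/40$ and $m$ solves (2). Since $\mu\ge1$, the bounds (13) hold.

## 5. Concentration of the ultraviolet shifts

**Lemma 5.** *For $1\le k<\Lambda$ and every row $c$,*
$$\|\xi^0_k-\gamma_k\|_2\le\frac C{\lambda\sqrt k},\qquad|\gamma_k-\langle\xi^c_k\rangle|\le\frac{C(|c|+\sqrt k)}{\lambda k}.$$

*Proof.* Put $n=k+1$ and $p=N_k$. For the first $n$ rows, take rows $0$ and $c$ and complete them with rows of the lowest available levels. For the first inequality we take $c=0$. Then
$$D:=\lambda^{-1}\max_{i,j\le n}|x_i-x_j|\le(|c|+\sqrt{2n})/\lambda .$$

*Step 1: a matrix hidden between two levels.* For $1\le i\le n$ let
$$\nu^i=(y^i_j-k)_{p-i<j\le p}.$$
The levels $k$ and $k+1$ both have multiplicity at least $n$. Hence $\nu^i\in[0,1]^i$, and the neighbouring coordinates $y^{i-1}_{p-i+1}=k$ and $y^{i-1}_{p+1}=k+1$ are frozen.

Condition on all coordinates except $\nu^1,\dots,\nu^{n-1}$. The only constraint on these is that they form a Gelfand–Tsetlin pattern with top row $\nu^n$. By (8) and (T3), they are distributed as the spectra of the corners of an $n\times n$ Hermitian matrix $H$ with spectrum $\nu^n$. The law of $H$ is the invariant law tilted by $\exp(-\sum x_iH_{ii}/\lambda)$. The shift of the first row at level $k$ is $H_{11}$.

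Let $h=\operatorname{Tr}H/n$, the average of $\nu^n$. Integrate by parts along infinitesimal conjugation by the $(j,1)$ matrix unit, $j\ne1$, with test function $H_{j1}g(H_{11})$. In the conditional law this gives
$$\big\langle(H_{11}-H_{jj})g-|H_{1j}|^2g'\big\rangle=\frac{x_j-x_1}\lambda\big\langle|H_{1j}|^2g\big\rangle .$$
Sum over $j$. The sum $\sum_{j\ne1}|H_{1j}|^2$ is the variance of a spectral measure on $[0,1]$, so it is at most $1/4$.

Put $\zeta=H_{11}-h$. The choice $g=1$ gives $n|\langle\zeta\rangle|\le D/4$. The choice $g=\zeta$ gives $n\|\zeta\|_2^2\le\frac14+\frac D4\|\zeta\|_2$. Therefore, conditionally and hence unconditionally,
$$|\langle\zeta\rangle|\le\frac D{4n},\qquad\|\zeta\|_2\le\frac D{4n}+\frac1{2\sqrt n}.\tag{15}$$
The variable $h$ is a function of $B_n$, so it is the same whether row $0$ or row $c$ comes first. This proves the second inequality of the lemma.

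*Step 2: the first row has little influence on $h$.* We use a shifted comparison of the kind used for height functions in [CEP]. We claim that for any two generic values $u,u'$ of $y^1$,
$$\langle y^n_j\mid y^1=u\rangle\le\langle y^n_{j+1}\mid y^1=u'\rangle\qquad(j<N).\tag{16}$$

Take arrays $y,y'$ with first rows $u,u'$. For $i\ge1$ and $0\le j\le N$, set $z^i_j=y^i_j$ and $z'^i_j=y'^i_{j+1}$, with $z^i_0=-\infty$ and $z'^i_N=+\infty$.

The bounds $e_j\le y^i_j\le e_{j+i}$ show that $z^i_j\le z'^i_j$ whenever $i=1$, or either coordinate is frozen or infinite. So replacing $(z,z')$ by $(z\wedge z',z\vee z')$ only exchanges free coordinates, within rows $i\ge2$.

This replacement preserves interlacing. It preserves the product of the two exponential factors in (8), because these treat all coordinates of a row alike. It does not decrease the product of the two Vandermonde factors. For the indices $1\le j<N$ this is (6), and the remaining factors $z^N_N-z^N_j$ and $z'^N_j-z'^N_0$ can only increase.

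Holley's inequality now gives (16). As reference measure in each coordinate, take Lebesgue measure plus unit atoms at $0,1,\dots,\Lambda,\pm\infty$, and set the densities to zero when a free coordinate sits at an atom.

Sum (16) over $p-n<j<p$, and use $\nu^n\in[0,1]^n$ for the two unpaired terms. It follows that $\langle h\mid y^1\rangle$ takes its values in an interval of length $1/n$. With row $0$ first,
$$\xi_k^0=\langle h\mid y^1\rangle+\langle\zeta\mid y^1\rangle .$$
So the standard deviation of $\xi^0_k$ is at most $1/n+\|\zeta\|_2$, and (15) finishes the proof. ∎

## 6. Wave function renormalization and proof of (A)

Let
$$R_a(t)=-\frac{F_a'(t)}{F_a(t)}=\sum_l\frac{\xi_l^a}{(l+t)(l+t+\xi_l^a)} .$$
Both $F_a$ and $R_a$ increase with the shifts. By FKG and (13), $t\langle R_0(t)\rangle\le\sigma(t)\le19\lambda$ for $t\ge1$. Also $\gamma_\Lambda\le\sum\omega_k\le304\lambda\Lambda$. Together these give
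$$\sum_{l\le t}\gamma_l\le C\lambda t\qquad(t\ge1).\tag{17}$$

Let $V_l$ be the $N\times(l+1)$ block of $\Phi$ formed by the columns of level $l$. Put
$$W_l=\lambda V_lV_l^*,\qquad\mathbf F(t)=1+\sum_l\frac{W_l}{l+t}.$$
The matrix $\mathbf F(t)$ is positive, and its diagonal entries are the $F_a(t)$.

**Proposition 6.**

(a) *For all $a$ and $q,t\ge1$, we have $\|F_a(t)\|_q\le C_qf(t)$ and $\|F'_a(t)\|_q\le C_q\lambda f(t)/t$.*

(b) *As $\lambda\to0$, $\mathbf F_{ac}(t)/f(t)\to\delta_{ac}$ in every $L^q$, $q<\infty$, uniformly in $\Lambda$, $t\ge1$ and $|a|,|c|\le t/\lambda$.*

*Proof.* (a) By Lemma 2 it suffices to treat $a=0$. Write $\xi=\xi^0$ and $\eta=\lambda\log(1/\lambda)$. For $K\ge1$ put
$$\Gamma=\sum_{l<\Lambda}\frac{\gamma_l}{l+t},\qquad X_K=\sum_{K<l<\Lambda}\frac{\xi_l-\gamma_l}{l+t}.$$
Lemma 5 gives
$$\|X_K\|_1\le C\lambda^{-1}\sum_{l>K}l^{-3/2}\le C\lambda^{-1}K^{-1/2}.$$
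Jensen's inequality gives
$$\log f(t)\ge\sum_{l<\Lambda}\frac{\gamma_l}{l+t+1}\ge\Gamma-1.$$

We bound $F_0(t)$ from above in two ways. First, (10) gives
$$F_0(t)\le(K+2)\,e^{\Gamma+X_K}(1+\xi_\Lambda/\Lambda).$$
Take $K=(Cq/\lambda)^2$ with $C$ large. Then (T2) and (17) give $\|F_0(t)\|_q\le Cq^3\lambda^{-2}e^\Gamma$.

Second, take $K=t\lambda^{-4}$. Then $F_0(t)\le e^{\Gamma+X}$, where
$$X=X_K+\sum_{l\le K,\ l<\Lambda}\frac{\xi_l}{l+t}+\frac{\xi_\Lambda}\Lambda .$$
The variable $X$ is log-concave. Summing (17) dyadically gives $\|X\|_1\le C\eta$. So $\|F_0(t)\|_q\le e^{\Gamma+C\eta}$ once $q\eta$ is small enough.

For each $q$, the second bound covers small $\lambda$ and the first covers the remaining $\lambda$. This proves $\|F_0(t)\|_q\le C_qf(t)$, and also
$$\log f(t)\le\Gamma+C\eta.\tag{18}$$

Next, $R_0(t)\le\sum\xi_l/(l+t)^2$. This sum is log-concave, with mean at most $C\lambda/t$ by (17). The bound on $F_0'=-F_0R_0$ follows from (T2) and Hölder's inequality.

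(b) Let $|c|\le t/\lambda$ and let $a\ne c$ be arbitrary. Put row $a$ first and row $c$ second. By the matrix determinant lemma, $\det(B_2+t)/\det(E+t)$ is the $\{a,c\}$ principal minor of $\mathbf F(t)$. Hence
$$Q:=F_c-\frac{|\mathbf F_{ac}|^2}{F_a}=\frac{\det(B_2+t)}{\det(B_1+t)}=\prod_j\frac{y^2_j+t}{y^1_j+t}.$$
All factors are at least $1$. Keeping only those with $j=N_k-1$ or $j=N_k$, we get
$$\log Q\ge\sum_{K<k<\Lambda}\frac{(y^2_{N_k-1}-k)+(y^2_{N_k}-k)-\xi^a_k}{k+1+t}.$$
The numerator is the reflection of $\xi_k^a$ in its conditional interval. By Lemma 2 it has the law of $\xi^c_k$. With $K=t\lambda^{-4}$, Lemma 5, (17) and (18) give
$$\langle\log Q\rangle\ge\Gamma-C\eta-\frac CK-\frac{C|c|}{\lambda K}-\frac C{\lambda\sqrt K}\ge\log f(t)-C\eta .$$
On the other hand, $\langle Q\rangle\le\langle F_c\rangle\le f(t)$. Therefore
$$\Big\langle\frac Qf-1-\log\frac Qf\Big\rangle\le C\eta,\qquad\Big\langle\frac{F_c-Q}f\Big\rangle\le C\eta .$$
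So $Q/f\to1$, $F_c/f\to1$ and $|\mathbf F_{ac}|^2/(F_af)\to0$ in probability. Part (a) and the bound $|\mathbf F_{ac}|^2\le F_aF_c$ give the asserted convergence in $L^q$. ∎

**Proof of (A).** Proposition 4 provides $m$. By (10),
$$\sum_{|b|\le t}|\varphi_{ab}|^2=\frac1{\lambda Z}\sum_{k\le t}w_k^a\le\frac{4t^2|F_a'(t)|}{\lambda Z}.$$
Proposition 6(a) and $f(t)\le f(1)=Z$ give (3).

Summing over $a$ gives $\|\sum_{|a|,|b|\le t}|\varphi_{ab}|^2\|_q\le C_qt^3$. So all moments of the $\mathcal H_s$ norm are bounded uniformly in $\Lambda$ and $\lambda$, for every $s>3$. The embeddings $\mathcal H_s\subset\mathcal H_{s'}$, $s<s'$, are compact. This gives tightness, and uniform integrability gives convergence of moments. ∎

## 7. Ward identities and proof of (B)

The Ward identity of [DGMR] rotates two rows of $\Phi$. We need a version localized at one level of columns. It is modelled on the flows of Sklyanin's quadratic Poisson bracket, and we verify it directly. Its consequence (4) is a counterpart of the algebraic recursion in [GW2].

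Let $A^{ca}$ be the matrix unit with entry $1$ at $(c,a)$. Fix $a\ne c$ and a level $k$, and put
$$A=A^{ca},\qquad\mathbf F^{(k)}=1+\sum_{l\ne k}\frac{W_l}{l-k}.$$
Treating $V_l$ and $V_l^*$ as independent variables, define a complex vector field $\delta$ by
$$\delta V_k=\mathbf F^{(k)}AV_k,\qquad\delta V_k^*=-V_k^*A\mathbf F^{(k)},$$
$$\delta V_l=-\frac{W_kAV_l}{k-l},\qquad\delta V_l^*=\frac{V_l^*AW_k}{k-l}\qquad(l\ne k).$$

**Lemma 7.** *For every polynomial $O$, and every smooth compactly supported function $O$ of some of the entries,*
$$\langle\delta O\rangle=(|c|-|a|)\,\langle O\,(V_kV_k^*)_{ac}\rangle.\tag{19}$$

*Proof.* The matrix $\mathbf F^{(k)}$ does not involve $V_k$, and $W_k$ does not involve $V_l$ for $l\ne k$. By cyclicity of the trace, the contributions of $V_l$ and $V_l^*$ to the divergence cancel for each $l$. So $\delta$ is divergence free, and $\langle\delta O\rangle=\langle O\,\delta S\rangle$.

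For $l\ne k$ we have
$$\delta W_l=\frac{W_lAW_k-W_kAW_l}{k-l},\tag{20}$$
while $\delta W_k=[A,W_k]-\sum_{l\ne k}\delta W_l$. With $W=\sum_lW_l$, it follows that
$$\delta W=[A,W_k],\qquad\delta\sum_ll\operatorname{Tr}W_l=-\operatorname{Tr}W[A,W_k]=-\tfrac12\,\delta\operatorname{Tr}W^2 .$$
Now $\lambda S=\operatorname{Tr}(E+m)W+\sum_l l\operatorname{Tr}W_l+\frac12\operatorname{Tr}W^2$. The variations of the last two terms cancel. Thus
$$\lambda\,\delta S=\operatorname{Tr}E[A,W_k]=(|c|-|a|)(W_k)_{ac}.\qquad∎$$

**Proof of (B).** Take $k=|b|$, $l=|d|$ and $O=(W_l)_{ca}$. By (19) and (20),
$$(|c|-|a|)(k-l)\,\langle(W_k)_{ac}(W_l)_{ca}\rangle=\lambda\,\langle w^a_kw^c_l-w^c_kw^a_l\rangle .$$
By symmetry within levels, each side is a sum of $(k+1)(l+1)$ equal terms. Both sides are quartic in $\Phi$, so dividing by $Z^2$ gives (4) at finite cutoff. By (A), it passes to the limit. ∎

## 8. Proof of (C)

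Let $\kappa$ be a weak limit of the laws of $\varphi$ along a sequence with $\lambda\to0$ and $\Lambda\to\infty$. The bounds in (A) are uniform in $\lambda$. So it suffices, for the first assertion, to show that $\kappa$ is the free field of mass $\mu$.

For a finite set $J$ of matrix positions, let $\kappa_J$ be the marginal of $\kappa$, and put
$$S_J=\sum_{(a,b)\in J}(|a|+|b|)|\varphi_{ab}|^2.$$

*Step 1: the measure $e^{S_J}\kappa_J$ is invariant under the unitary group of $\mathbb C^J$.*

This property passes to subsets of $J$. So we may take $J=\{|a|,|b|\le n\}$ with $n\ge1$.

For a matrix $\mathsf A$ acting on $\mathbb C^J$, let $\delta_{\mathsf A}$ be the vector field $\delta\varphi=\mathsf A\varphi$, $\delta\varphi^*=-\varphi^*\mathsf A$. Let $\mathfrak g$ be the set of $\mathsf A$ such that
$$\int\delta_{\mathsf A}O\;e^{S_J}d\kappa_J=0\qquad\text{for all }O\in C_c^\infty(\mathbb C^J).$$
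It is a complex Lie algebra.

Fix $k\le n$. The coefficient of $W_l$ in $\mathbf F^{(k)}-\mathbf F(1)$ is $O_k((l+1)^{-2})$. Since $W_l\ge0$, the $(a,c)$ entry of this difference is $O_k(|F_a'(1)|+|F_c'(1)|)$. Proposition 6 therefore shows that $\mathbf F^{(k)}/Z$ tends entrywise to the identity matrix in every $L^q$. By (3), $W_k/Z$ tends entrywise to $0$.

Divide (19) by $Z$ and pass to the limit. With $P_k$ the projection on level $k$ and $\mathsf A=A^{ca}\otimes P_k$, we get $\int\delta_{\mathsf A}O\,d\kappa_J=\int O\,\delta_{\mathsf A}S_J\,d\kappa_J$. Thus $A^{ca}\otimes P_k\in\mathfrak g$. By transposition symmetry, $P_k\otimes A^{db}\in\mathfrak g$ for $d\ne b$.

If $|a|\ne|c|$ and $b\ne d$, then
$$[A^{ca}\otimes P_{|d|},\,P_{|a|}\otimes A^{db}]=A^{ca}\otimes A^{db}.$$
These matrix units are the edges, in both orientations, of a connected graph on $J$. So they generate $\mathfrak{sl}(\mathbb C^J)$. Hence $e^{S_J}\kappa_J$ is invariant under the special unitary group. That group is transitive on spheres, which proves Step 1.

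*Step 2: $r=|\varphi_{00}|^2$ is log-concave under $\kappa$.*

By (11), $|\varphi_{00}|^2=(\xi^0_0/\lambda)(\Pi^0_0/Z)$. Moreover,
$$\frac1{1+\xi_0^0}\le\frac{\Pi^0_0}{F_0(1)}\le\exp\sum_{l\ge1}\frac{\xi_l^0}{l^2}.$$
By (17) and Proposition 6(b), $\Pi_0^0/Z\to1$ in probability. So $r$ is the limit in law of the log-concave variables $\xi^0_0/\lambda$. Its mean is $1/\mu$. By (T2), $r>0$ almost surely and $\int r^2d\kappa\le2/\mu^2$.

*Step 3: identification of $\kappa$.*

We use equivalence of ensembles, as in [DF]. Fix a finite $J\ni(0,0)$ and put $\varrho=\sum_J|\varphi_{ab}|^2$. For large $n$, add to $J$ the shell $\{|a|+|b|=n\}$, which has $M_n=\binom{n+3}3$ elements. Let $T>0$ be the sum of $|\varphi_{ab}|^2$ over the enlarged set.

By Step 1, given $T$, the entries in $J$ have density proportional to $e^{-S_J+n\varrho}(T-\varrho)_+^{M_n-1}$. Up to a constant, this equals $e^{-S_J-\mu_n\varrho}\chi_n(\varrho)$, where
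$$\mu_n=\frac{M_n-1}T-n,\qquad\chi_n(\varrho)=\big[e^{\varrho/T}(1-\varrho/T)_+\big]^{M_n-1}.$$
The function $\chi_n$ is non-increasing and at most $1$. If $\mu_n$ is bounded above, then $T\to\infty$ and $M_n/T^2=O(1/n)$, so $\chi_n\to1$ locally uniformly.

Along a numerical sequence $\mu_n\to\mu'\in[-\infty,\infty]$ there are three cases.

* If $0<\mu'<\infty$, the conditional law tends to the free field of mass $\mu'$, by dominated convergence.
* If $\mu'=\infty$, it tends to the point mass at $0$. Indeed, each $|\varphi_{ab}|^2$ is dominated by an exponential variable of rate $\mu_n$.
* If $\mu'\le0$, it escapes to infinity. Indeed, fix $\varepsilon>0$ and condition on the other entries, taken in a bounded set. Then $r$ eventually dominates the law with density proportional to $e^{-\varepsilon r}\chi_n(\varrho)$, and this tends to the exponential law of rate $\varepsilon$.

Take a weak limit point of the laws of the random variables $\mu_n$ on $[-\infty,\infty]$. Test against continuous functions with compact support in $\mathbb C^J\setminus\{0\}$. Since $\kappa_J(\{0\})=0$, we find that $\kappa_J$ is a mixture of free fields, with a probability law $\pi$ for the mass $\mu'\in(0,\infty)$.

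By Step 2,
$$\int\frac{d\pi}{\mu'}=\frac1\mu,\qquad\int\frac{2\,d\pi}{\mu'^2}\le\frac2{\mu^2}.$$
So $1/\mu'$ has zero variance, and $\pi$ is the point mass at $\mu$. This proves convergence to the free field.

A diagonal argument gives the same convergence of moments for continuum measures as $\lambda\to0$. Insert it in (4) and use
$$C_{ab}C_{cd}-C_{cb}C_{ad}=(|c|-|a|)(|d|-|b|)\,C_{ab}C_{cb}C_{cd}C_{ad}.$$
This gives (5).

Finally, a continuum measure is invariant under multiplying any row or column by a phase. If it were Gaussian, its entries would be independent and centred, so the left side of (5) would vanish. For small $\lambda>0$ it does not. ∎

## 9. Proof of (D)

We first show that
$$\frac{|a|\,G_{a0}}{f(|a|)}\to1\qquad\text{as }\lambda\to0\text{ and }|a|\to\infty,\text{ uniformly in }\Lambda\ge|a|.\tag{21}$$

For the upper bound, fix $\beta\in(0,1)$ and apply Lemma 3 with $L=\lfloor\beta|a|\rfloor$ and $t=\beta^2|a|$. By (13), $f(t)\le\beta^{-38\lambda}f(|a|)$ once $t\ge1$. So the upper limit in (21) is at most $(1+\beta)/(1-\beta)$. Now let $\beta\to0$.

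For the lower bound, apply Lemma 2 to the rows $a$ and $0$, and put $\tau=|a|\,y^2_1/\lambda$. Given $\mathcal G$, the variable $\xi^a_0$ is a truncated exponential and is independent of $\Pi^a_0$. So (11) gives
$$|a|\,G_{a0}=\Big\langle\Big(1-\frac\tau{e^\tau-1}\Big)\Pi_0^a\Big\rangle .$$
We have $\tau\ge|a|\,\xi^0_0/\lambda$. By §8, $\xi_0^0/\lambda$ tends in law to an exponential variable, so $\tau\to\infty$ in probability. Also $\Pi^a_0\ge F_a(|a|)/(1+1/|a|)$, and $F_a(|a|)/f(|a|)\to1$ by Proposition 6(b). Fatou's lemma completes the proof of (21).

Thus $\omega_k/(\lambda f(k))\to1$ as $\lambda\to0$ and $k\to\infty$. By (13), for $k,t\ge1$ the ratio $f(k)/f(t)$ lies between $1$ and $(t/k)^{19\lambda}$.

Now let $\lambda\to0$, $t\to\infty$ and $\Lambda/t\to\infty$ in (12). The term $k=0$ contributes at most $t^{-1/2}$ to $\sigma(t)/\lambda$. By (14), the other terms form a Riemann sum in $u=k/t$, dominated by $6\max(1,u^{-1/2})(1+u)^{-2}$. Hence
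$$\frac{\sigma(t)}\lambda\to\int_0^\infty\frac{du}{(1+u)^2}=1 .$$

So there are $\lambda_1$ and $t_0$ such that $|\sigma(t)-\lambda|\le\varepsilon\lambda$ for $\lambda\le\lambda_1$ and $t_0\le t\le\Lambda/t_0$. The rest of $[1,3\Lambda]$ has bounded logarithmic length, and $0\le\sigma\le\frac12$ there. Integrating $\sigma(t)\,dt/t$ gives
$$C^{-1}t^{-(1+\varepsilon)\lambda}\le\frac{f(t)}Z\le C\,t^{-(1-\varepsilon)\lambda}\qquad(1\le t\le3\Lambda),$$
with $C=C(\varepsilon,\mu)$.

Take $t=3\Lambda$ and use $1\le f(3\Lambda)\le3$ to get the bounds on $Z$. Take $t=|a|$ and use (21), decreasing $\lambda_1$ and increasing $C$ if necessary, to get the bounds on $\langle|\varphi_{a0}|^2\rangle=G_{a0}/Z$. ∎
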